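\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\SL{\mathrm{SL}}
\def\NT{\mathcal N}
\def\MM{\mathscr M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\mean}{mean}

\begin{document}
\title[The degree of the trace field of a Dehn filling]{On the degree of the
trace field of a hyperbolic Dehn filling: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases}: Dehn filling, trace field,
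$A$-polynomial, Weil height, gap principle, Lehmer's conjecture.}
\thanks{{\em 2020 Mathematics Subject Classification}: 57K32, 11R06, 11G50.}

\begin{abstract}
Garoufalidis and Jeon proved, under Lehmer's conjecture, that the degree of the
trace field of the $p/q$-Dehn filling of a $1$-cusped hyperbolic $3$-manifold
is comparable to $\max\{|p|,|q|\}$. We give a short proof, whose only estimate
is one application of the product formula. In a separate last section we show
that Lehmer's conjecture can be dropped from the statement.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{Main result}
The traces of the holonomy of a complete orientable hyperbolic $3$-manifold $M$
of finite volume generate a number field $K(M)$, the trace field of $M$.
Suppose that $M$ has one cusp, and fix a basis $\mu,\lambda$ of the peripheral
subgroup. By a theorem of Thurston~\cite{Th}, the Dehn filling $M_{p/q}$ is
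hyperbolic for \emph{almost all} $(p,q)$, by which we always mean all but
finitely many coprime pairs. Hodgson showed that $\deg K(M_{p/q})$ tends to
infinity (see \cite{LR,Jeon}), and Garoufalidis and Jeon determined its order
of growth.

\begin{theorem}[{\cite[Thm.~1.2]{GJ}}]\label{main}
Assume Lehmer's conjecture. For every $1$-cusped hyperbolic $3$-manifold $M$
there is a constant $C=C_M$ such that all hyperbolic fillings $M_{p/q}$ satisfy
\begin{equation}\label{eq.main}
\frac1C\max\{|p|,|q|\}\le \deg K(M_{p/q})\le C\max\{|p|,|q|\}.
\end{equation}
\end{theorem}

The proof in \cite{GJ} locates and counts the roots of a polynomial by a
local analysis of the $A$-polynomial curve at infinity, and then covers the
$(p,q)$-plane sector by sector with changes of basis. Our purpose is to give a
proof which locates no root and treats all slopes at once. Section~\ref{sec.pre}
sets up the problem, the estimate is Lemmas~\ref{lem.gap}--\ref{lem.height},
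and Theorem~\ref{main} is deduced in Section~\ref{sec.proof}.

Section~\ref{sec.without}, which plays no part in that proof, adds the
following. In \cite[Thm.~4.1]{GJ} it was obtained for $p/q$ in certain bounded
intervals.

\begin{theorem}\label{uncond}
The inequalities \eqref{eq.main} hold without assuming Lehmer's conjecture.
\end{theorem}

\subsection{Key observation}
Consider the model equation of \cite[\S1.2]{GJ}, written as
\[
t^{2p}(t^{2q}-1)=t^{p+q}+t^{2q}-1,
\]
in the range $p\ge 2q>0$. Let $t$ be a root of degree $d$ and put
$\beta=t^{2q}-1$. The difficulty met in \cite{GJ} is that a conjugate of $t$
can be unusually large when the corresponding conjugate of $\beta$ is small.
But $\beta$ is a non-zero algebraic integer, so its conjugates cannot be small
on average. For a conjugate $t_i$ of $t$ we have $|t_i^{2q}-1|\le 2$ if
$|t_i|\le1$, while the equation gives $|t_i^{2q}-1|\le 3|t_i|^{q-p}$ if
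$|t_i|>1$. Multiplying,
\[
1\le\prod_{i=1}^d|t_i^{2q}-1|\le 3^d\,\MM(t)^{-(p-q)},
\]
where $\MM(t)$ is the Mahler measure. Lehmer's conjecture now bounds $d$ below
by a constant multiple of $p$.

All that was used is a long gap between two consecutive exponents. In general
such a gap exists by the pigeonhole principle, because the number of exponents
is bounded and their spread is comparable to $\max\{|p|,|q|\}$.

\subsection{Earlier work}
Lemma~\ref{lem.gap} is the gap principle of Lenstra~\cite{Len}, which extends
an idea of Cucker--Koiran--Smale~\cite{CKS}. It is combined with B\'ezout's
theorem, for another purpose, in \cite[\S2]{AKS}. The statement of
Lemma~\ref{lem.height} is a special case of the bounded height theorem of
Bombieri--Masser--Zannier~\cite{BMZ}, which Jeon applied to Dehn fillings, in
Habegger's more general form, in \cite[Thm.~3.11]{Jeon}. One could obtain
Theorem~\ref{main} by quoting that theorem, but this would only move the
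difficulty into the height theory of curves. Our point is that the case needed
follows in a few lines from the gap principle. The reduction to a polynomial in
one variable is that of Hodgson and of \cite{GJ}. Section~\ref{sec.without}
follows Dimitrov's proof of the Schinzel--Zassenhaus conjecture~\cite{Dim},
with a different capacity estimate.

\section{Preliminaries}\label{sec.pre}

Throughout, $N=\max\{|p|,|q|\}$. The letters $c$ and $C$ denote positive
constants that do not depend on $(p,q)$ and may change from line to line.

\subsection{The $A$-polynomial}
The $\SL_2(\BC)$-character variety of $\pi_1(M)$ is an affine algebraic set
defined over $\BQ$, whose coordinates are traces. Let $X$ be the union of its
components that contain a lift of the holonomy of $M$, together with their
Galois conjugates. Let $0\ne A(m,\ell)\in\BZ[m,\ell]$ be the $A$-polynomial of
$M$. We use the following standard form of the hyperbolic Dehn surgery theorem.

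\begin{theorem}[\cite{Th,NZ,CS,CCGLS}]\label{thm.thurston}
Every component of $X$ is a curve on which $\tr\mu$ is non-constant. For almost
all $(p,q)$, the manifold $M_{p/q}$ is hyperbolic, the core $\gamma$ of the
filling is a closed geodesic, and the holonomy lifts to a representation
$\rho\colon\pi_1(M_{p/q})\to\SL_2(\BC)$ whose character, pulled back to
$\pi_1(M)$, lies on $X$. The eigenvalues $m,\ell$ of $\rho(\mu),\rho(\lambda)$
on a common eigenvector satisfy $A(m,\ell)=0$, and $|m|,|\ell|\to1$ as
$N\to\infty$.
\end{theorem}

\subsection{The Dehn filling polynomial}
Let $F=\sum c_{i,j}m^i\ell^j$ be a non-zero integer polynomial. Its Newton
polygon $\NT(F)$ is the convex hull of the points $(i,j)$ with $c_{i,j}\neq0$.
Put
\[
e(i,j)=pj-qi,\qquad
F_{p,q}(x)=F(x^{-q},x^p)=\sum c_{i,j}\,x^{e(i,j)},\qquad
W_F(p,q)=\max_{\NT(F)}e-\min_{\NT(F)}e .
\]
Call $F$ \emph{non-degenerate} if $\NT(F)$ is not contained in a line. In that
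case $W_F$ is a norm on $\BR^2$, so
\begin{equation}\label{eq.width}
cN\le W_F(p,q)\le CN.
\end{equation}

Since $\mu^p\lambda^q=1$ in $\pi_1(M_{p/q})$, we can orient $\gamma$ so that
$\mu=\gamma^{-q}$ and $\lambda=\gamma^p$. Let $t$ be an eigenvalue of
$\rho(\gamma)$, so that $(m,\ell)=(t^{-q},t^p)$. As $\rho(\gamma)$ is
loxodromic, $|t|\neq1$.

\begin{lemma}\label{lem.reduce}
For almost all $(p,q)$ the following hold.
\begin{enumerate}
\item[(a)] $t$ is algebraic and $\frac12\deg t\le\deg K(M_{p/q})\le C\deg t$.
\item[(b)] $F_{p,q}(t)=0$ for some non-degenerate irreducible factor $F$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first inequality holds because $t+t^{-1}\in K(M_{p/q})$. For the
second, $K(M_{p/q})$ is generated by the coordinates of the character of
$\rho$, which is a point of $X$. All conjugates of this point over $\BQ(t)$ lie
in the fibre of $\tr\mu\colon X\to\BC$ over $t^q+t^{-q}$. The fibres of this
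map have bounded cardinality, since it is non-constant on each of the finitely
many curves that make up $X$.

(b) Some irreducible factor $F$ of $A$ vanishes at $(m,\ell)$. If $F$ is
degenerate, it is a monomial times a polynomial in $m^a\ell^b$, where
$(a,b)\ne(0,0)$ depends only on $F$. Then $t^{bp-aq}=m^a\ell^b$ lies in a fixed
finite set. Its modulus tends to $1$, so it equals $1$ once $N$ is large. Since
$|t|\ne1$ this forces $bp=aq$, which holds for only two coprime pairs.
\end{proof}

\subsection{Heights and Lehmer's conjecture}
We refer to \cite[Ch.~1]{BG}. For a place $w$ of a number field $k$, let
$|\cdot|_w$ extend the usual real or $p$-adic absolute value of $\BQ$, and put
$d_w=[k_w:\BQ_w]/[k:\BQ]$. The archimedean weights $d_w$ add up to $1$, and the
product formula says that $\sum_w d_w\log|\beta|_w=0$ for $\beta\in k^*$. The
height of $\alpha\in k^*$ is $h(\alpha)=\sum_w d_w\log^+|\alpha|_w$, where
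$\log^+=\max\{0,\log\}$. It satisfies
\begin{equation}\label{eq.h}
h(\alpha^n)=|n|\,h(\alpha),\qquad
h(\alpha)\deg\alpha=\log\MM(\alpha).
\end{equation}
Here $\MM(\alpha)=|a|\prod_i\max\{1,|\alpha_i|\}$ is the Mahler measure of the
minimal polynomial $a\prod_i(x-\alpha_i)$ of $\alpha$ over $\BZ$.

\begin{conjecture}[Lehmer]
There is $c_0>0$ such that $\log\MM(\alpha)\ge c_0$ for every non-zero
algebraic number $\alpha$ that is not a root of unity.
\end{conjecture}

\section{Heights of the roots of the Dehn filling polynomial}\label{sec.height}

\begin{lemma}[Gap principle]\label{lem.gap}
Let $f,g\in\BZ[x^{\pm1}]$ be such that all exponents of $f$ are at most $u$ and
all exponents of $g$ are at least $v>u$. Suppose that the absolute values of
their coefficients add up to at most $L$. If $\alpha\ne0$ is algebraic and
$f(\alpha)=-g(\alpha)\neq0$, then
\[
(v-u)\,h(\alpha)\le\log L.
\]
\end{lemma}

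\begin{proof}
Put $\beta=\alpha^{-v}f(\alpha)=-\alpha^{-v}g(\alpha)$. For a place $w$ of
$\BQ(\alpha)$, let $L_w=L$ if $w$ is archimedean and $L_w=1$ otherwise. If
$|\alpha|_w>1$, the first expression for $\beta$ gives
$|\beta|_w\le L_w|\alpha|_w^{u-v}$. If $|\alpha|_w\le1$, the second gives
$|\beta|_w\le L_w$. In both cases
\[
\log|\beta|_w+(v-u)\log^+|\alpha|_w\le\log L_w .
\]
Multiply by $d_w$, sum over $w$, and apply the product formula to $\beta$.
\end{proof}

\begin{lemma}\label{lem.height}
Let $F\in\BZ[m,\ell]$ be irreducible and non-degenerate. There is a constant
$C$, depending only on $F$, such that $N\,h(\alpha)\le C$ whenever
$(p,q)\neq(0,0)$ and $\alpha\ne0$ is an algebraic number with
$F_{p,q}(\alpha)=0$.
\end{lemma}

\begin{proof}
Let $F$ have $n$ terms, and let $L=\sum|c_{i,j}|$. By \eqref{eq.width}, the
exponents $e(i,j)$ of these terms have two consecutive values $u<v$ with
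$v-u\ge cN/n$. Let $G$ be the sum of the terms of $F$ with $e(i,j)\le u$.

If $G_{p,q}(\alpha)\ne0$, apply Lemma~\ref{lem.gap} to $G_{p,q}$ and
$(F-G)_{p,q}$. It gives $N\,h(\alpha)\le (n/c)\log L$.

If $G_{p,q}(\alpha)=0$, then $(\alpha^{-q},\alpha^p)$ is a common zero of $F$
and $G$. Now $F$ does not divide $G$, because $W_G(p,q)<W_F(p,q)$ and widths
add under multiplication. As $F$ is irreducible, $F$ and $G$ have finitely many
common zeros, by B\'ezout's theorem. There are fewer than $2^n$ possibilities
for $G$, so $(\alpha^{-q},\alpha^p)$ lies in a finite set that depends only on
$F$. Hence $N\,h(\alpha)=\max\{h(\alpha^{-q}),h(\alpha^p)\}$ is bounded.
\end{proof}

\section{Proof of the main theorem}\label{sec.proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Finitely many fillings affect only the constant, so we may assume that $N$ is
large. Take $t$ and $F$ as in Lemma~\ref{lem.reduce}; there are finitely many
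possibilities for $F$. It suffices to show that $cN\le\deg t\le CN$.

Since $(p,q)$ is coprime and $N$ is large, the terms of $F$ have distinct
exponents $e(i,j)$. Thus $F_{p,q}\neq0$, and $\deg t\le W_F(p,q)\le CN$.

Since $|t|\ne1$, the number $t$ is not a root of unity. Lehmer's conjecture,
\eqref{eq.h} and Lemma~\ref{lem.height} give
\begin{equation}\label{eq.final}
c_0\le\log\MM(t)=h(t)\deg t\le\frac{C}{N}\deg t .
\end{equation}
This is the lower bound.
\end{proof}

\section{Removing Lehmer's conjecture}\label{sec.without}

For Theorem~\ref{uncond} we replace the sum $\sum\log^+|t_i|$ over the
conjugates of $t$ by the sum of squares $\sum(\log^+|t_i|)^2$. We bound it
above by $C/N$ and below by $c/\deg t$.

\subsection{The upper bound}
The coefficients of $F$ along an edge of $\NT(F)$, read in order, are the
coefficients of the \emph{edge polynomial} of that edge. All roots of the edge
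polynomials of $A$ are roots of unity \cite[\S5]{CCGLS}. The same holds for
each factor of $A$, since its edge polynomials divide those of $A$.

\begin{lemma}\label{lem.upper}
Let $F\in\BZ[m,\ell]$ be non-degenerate, and suppose that all roots of its edge
polynomials have modulus $1$. Then for almost all $(p,q)$ the roots $\alpha$ of
$F_{p,q}$ satisfy $\sum_\alpha(\log^+|\alpha|)^2\le C/N$.
\end{lemma}

\begin{proof}
For almost all $(p,q)$, the function $e$ attains its maximum on $\NT(F)$ at a
single vertex $V$. Let $w_1,w_2$ be the primitive vectors along the two edges
leaving $V$, and let $k_i=-e(w_i)\geq 1$. As $w_1,w_2$ are linearly independent,
we may number them so that $k_2\ge cN$. A lattice point of $\NT(F)$ off the
first edge has the form $V+aw_1+bw_2$ with $a\ge0$ and $b\ge c$. Therefore
\[
y^{e(V)}F_{p,q}(1/y)=Q(y^{k_1})+R(y),\qquad
|R(y)|\le C|y|^{cN}\quad\text{for }|y|\le1,
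\]
where $R$ is a polynomial and $Q$ is the polynomial of the first edge. Write
$Q(z)=Q(0)\prod_{j=1}^r(1-z/\zeta_j)$, where $|Q(0)|\ge1$ and $|\zeta_j|=1$.

Let $s>0$. Since $Q$ has no zero in the open unit disc, Jensen's formula and
the inequality $\log(1+x)\le 2r\,x^{1/(2r)}$, valid for $x\geq 0$, give
\[
\sum_\alpha\max\{0,\log|\alpha|-s\}
=\mean_{|y|=\exp(-s)}\log\Big|1+\frac{R(y)}{Q(y^{k_1})}\Big|
\le C\exp(-cNs)\mean_{|z|=\exp(-k_1s)}|Q(z)|^{-1/(2r)} .
\]
By the inequality of arithmetic and geometric means,
$|Q(z)|^{-1/(2r)}\le\frac1r\sum_j|1-z/\zeta_j|^{-1/2}$. Also
$|1-z|\ge|\sin\arg z|$. So the last mean is at most
$\frac1{2\pi}\int_0^{2\pi}|\sin\theta|^{-1/2}d\theta<\infty$. Now integrate
over $0<s<\infty$. The left side gives
$\frac12\sum_\alpha(\log^+|\alpha|)^2$, and the right side gives at most $C/N$.
\end{proof}

\subsection{The lower bound}
Dimitrov uses a theorem of Dubinin, which bounds the logarithmic capacity of a
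union of radial segments in terms of the longest one. We need a bound that
takes all the lengths into account.

\begin{lemma}\label{lem.cap}
Let $a_1,\dots,a_n\in\BC^*$, $\epsilon_j=\log^+|a_j|$ and
$H=\bigcup_j[0,a_j]$. Then
\[
\log\capa H\le 6\sum_j\epsilon_j^2-\frac1{4n}.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the uniform probability measure on the unit circle, and put
$D(\psi)=\frac1{2\pi}\int_\BC|\nabla\psi|^2$. We first check that a compactly
supported Lipschitz function $\psi$ with $\psi\ge\log^+|z|$ on $H$ satisfies
\begin{equation}\label{eq.dirichlet}
\log\capa H\le 2\int\psi\,d\sigma+D(\psi).
\end{equation}
Let $\nu$ be the equilibrium measure of $H$, and let $U$ be the logarithmic
potential of $\nu-\sigma$. This signed measure has mass zero, so its energy is
$D(U)$ (see \cite[Ch.~I]{Lan}). The potential of $\sigma$ is $-\log^+|z|$, so
$D(U)=-\log\capa H+2\int\log^+|z|\,d\nu$. Moreover
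\[
2\int\psi\,d(\nu-\sigma)=\frac1\pi\int_\BC\nabla\psi\cdot\nabla U\le D(\psi)+D(U).
\]
These two relations imply \eqref{eq.dirichlet}.

View $\BC^*$ as a flat cylinder with the metric $|dz|/|z|$; by conformal
invariance, $D$ can be computed in this metric. For $|\zeta|=1$ and $r\ge0$ let
$T_{\zeta,r}=\max\{0,r-\dist(\cdot,\zeta)\}$, extended by zero at the origin.
Then
\[
D(T_{\zeta,r})\le \frac{r^2}2,\qquad
\int T_{\zeta,r}\,d\sigma\le\frac{r^2}{2\pi},
\]
with equality if $r\le\pi$. The rays from $0$ through the $a_j$ cut the unit
circle into at most $n$ arcs, with midpoints $\zeta_i$ and half-lengths $r_i$.
Since $\sum r_i=\pi$, we have $\sum r_i^2\ge\pi^2/n$. Put
\[
\psi_1=\max_j T_{a_j/|a_j|,\,2\epsilon_j},\qquad
\psi_2=\frac1{2\pi}\sum_iT_{\zeta_i,r_i},\qquad \psi=\psi_1-\psi_2 .
\]
On $H$ we have $\psi_1\ge\log^+|z|$ and $\psi_2=0$. The supports of the terms
of $\psi_2$ have disjoint interiors. Using $D(\psi)\le2D(\psi_1)+2D(\psi_2)$ in
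\eqref{eq.dirichlet}, we get
\[
\log\capa H\le
\Big(\frac4\pi+4\Big)\sum_j\epsilon_j^2
+\Big(-\frac1{2\pi^2}+\frac1{4\pi^2}\Big)\sum_ir_i^2
\le6\sum_j\epsilon_j^2-\frac1{4n}.\qedhere
\]
\end{proof}

We also use P\'olya's rationality theorem (\cite{Pol}; see \cite[\S4]{Dim}): a
series in $\BZ[[1/z]]$ is rational if it continues holomorphically to the
complement, in the Riemann sphere, of a compact set $H\subset\BC$ with
connected complement and $\capa H<1$. Apart from Lemma~\ref{lem.cap}, the next
proof is Dimitrov's.

\begin{theorem}\label{thm.square}
Let $\alpha\neq0$ be an algebraic integer that is not a root of unity, with
conjugates $\alpha_1,\dots,\alpha_d$. Then
\[
S(\alpha):=\sum_{i=1}^d(\log^+|\alpha_i|)^2\ge\frac1{960\,d}.
\]
\end{theorem}

\begin{proof}
If $\alpha^2$ has degree $d/2$, then $S(\alpha)=S(\alpha^2)/2$ and we conclude
by induction on $d$. So assume that $\alpha^2$ has degree $d$. Put
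$P_k(z)=\prod_i(z-\alpha_i^k)$; then $P_2$ is irreducible.

We have $P_4\equiv P_2\pmod 4$, a congruence of Smyth and Arnold
\cite[Lem.~2.1]{Dim}. Indeed, if $P_k(z)=E(z^2)+zO(z^2)$, then
$P_{2k}=(-1)^d(E^2-zO^2)$. This shows that $P_2\equiv P_1\pmod2$, and that
$P_{2k}$ modulo $4$ depends only on $P_k$ modulo $2$. Since
$\sqrt{1+4Y}\in\BZ[[Y]]$, it follows that
\[
f=\sqrt{P_4/P_2}\in\BZ[[1/z]].
\]
Let $H$ be the union of the $2d$ segments $[0,\alpha_i^2]$ and
$[0,\alpha_i^4]$. Its complement in the Riemann sphere is simply connected and
contains no zero or pole of $P_4/P_2$, so $f$ is holomorphic there.

If $f$ were rational, the simple zeros of $P_2$ would all be zeros of $P_4$.
Then $\alpha^2$ and $\alpha^4$ would be conjugate, so $h(\alpha)=0$, and
$\alpha$ would be a root of unity by Kronecker's theorem. Hence $\capa H\ge1$
by P\'olya's theorem, and Lemma~\ref{lem.cap} gives
$0\le 6\,(2^2+4^2)\,S(\alpha)-1/(8d)$.
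\end{proof}

\begin{proof}[Proof of Theorem~\ref{uncond}]
In Section~\ref{sec.proof}, Lehmer's conjecture entered only through the first
inequality of \eqref{eq.final}. If $t$ is not an algebraic integer, that
inequality holds with $c_0=\log2$. If $t$ is an algebraic integer, then since
its conjugates are roots of $F_{p,q}$, Theorem~\ref{thm.square} and
Lemma~\ref{lem.upper} give
\[
\frac1{960\deg t}\le S(t)\le\frac CN .
\]
In both cases $\deg t\ge cN$.
\end{proof}

\begin{remark}
For almost all $(p,q)$, the degenerate factors of $A$ contribute only roots of
unity to the non-zero roots of $A_{p,q}$, by the property of edge polynomials
recalled above. So both proofs bound the degree of every non-cyclotomic
irreducible factor of the Laurent polynomial $A_{p,q}$ between $cN$ and $CN$,
as in \cite[Thm.~2.5]{GJ}.
\end{remark}

\end{document}
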